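# The Segal conjecture for groups and spaces with finitely generated cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to the finite generation theorems of Venkov, Evens and Quillen. A space has finitely generated mod $p$ cohomology if and only if it is, $p$-adically and stably, a retract of a finite complex of classifying spaces of its $p$-toral subgroups. This yields a $p$-adic Segal conjecture for every group with finitely generated cohomology, with no hypothesis on its proper actions. It also shows that the cochain algebra of every such space is stratified, answering a question of Barthel, Castellana, Heard and Valenzuela.

## 1. Introduction

Fix a prime $p$. We write $H^*$ and $C^*$ for mod $p$ cohomology and cochains, and $\pi^*$ for the unreduced theory represented by the $p$-complete sphere.

### Known results

Carlsson [C] proved the Segal conjecture for finite groups. Lück [L] extended it to discrete groups $\Gamma$ with a finite model for $\underline E\Gamma$. For these, the cohomotopy of $B\Gamma$ is assembled in finitely many steps from the equivariant cohomotopy of finite subgroups. There are versions for compact Lie groups [F] and fusion systems [Rag], and chromatic finiteness theorems for compact orbispaces [LPS]. Each of these results starts from a given geometric model or Sylow subgroup. In each case the mod $p$ cohomology ring is finitely generated.

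Much less was known when only finite generation is assumed. Minh and Symonds [MS] characterized the pro-$p$ groups with this property. The paper [BCHV] asks for which such spaces $X$ the category of $C^*X$-modules is stratified. Stratification is known for finite and compact Lie groups [BIK, BG], for Kac–Moody groups and $H$-spaces [BCHV], and for $p$-local compact groups and groups with finite $\underline E\Gamma$ [CG].

### New results

We show that finite generation alone produces the geometric model.

A *torus* of rank $t$ is a group $(\mathbb Z/p^\infty)^t$. A *$p$-toral group* is a discrete group with a normal torus of finite $p$-power index. Let $X^\vee$ be the $p$-profinite completion of $X$. A *subgroup* of $X$ is a map $BP\to X^\vee$, with $P$ $p$-toral, that is essential on every subgroup of order $p$. Subgroups are *conjugate* if they are equivalent over $X^\vee$.

**Theorem A.** *For a connected space $X$ the following are equivalent.*

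1. *$H^*X$ is a finitely generated algebra.*
2. *There are subgroups $P_1,\dots,P_N$ of $X$ and integers $d_1,\dots,d_N$ with the following property. Let $F$ be any functor, preserving finite colimits, from $p$-profinite spaces over $X^\vee$ to a stable $\infty$-category. Then $F(X^\vee)$ is a retract of an iterated extension of $\Sigma^{d_1}F(BP_1),\dots,\Sigma^{d_N}F(BP_N)$.*

The finite subgroups of $X$ form an orbispace, which takes the place of $\underline E\Gamma$. Its Bredon cohomology $H^*_{\rm orb}$ is defined in §7. Write $A(P)$ for the Burnside ring.

**Theorem B (Segal conjecture).** *Let $X$ be connected with $H^*X$ finitely generated.*

1. *There are an integer $d$ and a spectral sequence*
$$E_2^{s,q}=H^s_{\rm orb}\big(X;\ P\mapsto \pi^q_P(*)^\wedge_p\big)\Longrightarrow \pi^{s+q}(X),$$
*concentrated in $0\le s\le d$ and $q\le0$. In particular, $\pi^n(X)=0$ for $n>d$.*
2. *The kernel of $\pi^0(X)\to\lim_P A(P)^\wedge_p$ is nilpotent, where $P$ runs over the finite subgroups of $X$.*
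3. *$X$ has finitely many conjugacy classes of finite subgroups if and only if one power of $p$ kills $H^n(X;\mathbb Z_p)$ for all large $n$. In that case the map in (2) has finite kernel and cokernel, each $\pi^n(X)$ is a finitely generated $\mathbb Z_p$-module, and each Morava $K$-theory $K(m)^*X$, $m\geq1$, is finite dimensional. Moreover*
$$\pi^n(X)\otimes\mathbb Q\cong\bigoplus_{(P)}H^n(BC_X(P);\mathbb Q_p)^{{\rm Out}_X(P)}.$$

Here $BC_X(P)$ is the component of the subgroup in $(X^\vee)^{BP}$, and ${\rm Out}_X(P)\subset{\rm Out}(P)$ is its stabilizer.

**Theorem C.** *Let $X$ be connected with $H^*X$ finitely generated. Then $C^*X$ lies in the thick subcategory of $C^*X$-modules generated by the $C^*BV$, for $V$ an elementary abelian subgroup of $X$. The category of $C^*X$-modules is stratified by $H^*X$.*

These theorems apply to $B\Gamma$ for any discrete or topological group with finitely generated cohomology. Homotopical subgroups are unavoidable here: by the Kan–Thurston theorem, a torsion-free group can have the cohomology of $\mathbb Z/p$. Like [L], we use Carlsson's theorem as input. The substance of Theorem B is the bound $d$ and the finiteness statements.

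The proof follows the homotopical group theory of Dwyer and Wilkerson [DW2], without their finiteness assumption on $\Omega X$. It has two main new steps. Finite generation passes to central quotients (Lemma 3.3), and a Smith-type inequality forces fixed points to stabilize along a torus (Proposition 5.1).

## 2. Groups and subgroups

We work with $p$-profinite spaces. These are pro-objects in spaces having finitely many components and finitely many nonzero homotopy groups, all finite $p$-groups. Classifying spaces of $p$-toral groups are implicitly completed. We use the following standard facts.

* Completion preserves $H^*$. The functor $C^*$ detects equivalences. It takes colimits to limits, cofiltered limits to colimits, and pullbacks to tensor products (Eilenberg–Moore). The Serre spectral sequence and the Hurewicz theorem hold by passage to limits, and $\pi_0$ commutes with cofiltered limits [Mo; Lu1, §3].
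* For $V$ elementary abelian, $H^*(Y^{BV})=\mathsf T_VH^*Y$, where $\mathsf T_V$ is Lannes' exact functor. Homotopy classes $BV\to Y$ correspond to maps of unstable algebras. Homotopy fixed points of finite $p$-groups preserve finite colimits [La; Mo; Lu1, §3].
* A group object $G$ has a profinite classifying space, and $G$-actions correspond to fibrations over $BG$ [Lu2, Appendix E].
* For $p$-toral $P,P'$, the components of $BP'^{\,BP}$ are indexed by conjugacy classes of homomorphisms, and are the classifying spaces of their centralizers. Fibrations with fibre $BP$ and base $BP'$ come from group extensions. The ring $H^*BP$ is finitely generated [DW2, BLO].

Call $Y$ *tame* if $Y\to Y^{B\mathbb Z/p}$ is an equivalence. Tame spaces are closed under limits and finite colimits.

A *group* will mean a tame group object $G$ such that $\pi_0G$ has an open pro-$p$ subgroup. Tameness says that the null component of $BG^{B\mathbb Z/p}$ is $BG$. If $H^*X$ is finitely generated, the null component of $\mathsf T_{\mathbb Z/p}H^*X$ is $H^*X$ [DW1]. So $\Omega X^\vee$ is a group. The terms *pro-$p$*, *open subgroup* and *Sylow subgroup* refer to $\pi_0G$. Otherwise, *subgroup* means a map $BP\to BG$ as in §1.

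A *$G$-space* $Z$ will be a pointed tame $p$-profinite space with a $G$-action. We write $Z^P$ for homotopy fixed points. If $P=\bigcup P_k$ with $P_k$ finite, then $Z^P=\lim Z^{P_k}$, so $(-)^P$ preserves finite colimits. Likewise, a homotopy class $BP\to BG$ is the same as a compatible sequence of classes $BP_k\to BG$.

Splitting off null factors $\mathbb Z/p$ one at a time, tameness gives the following.

**(2.1)** *A map $BV\to BG$ with $V$ elementary abelian factors as a surjection $V\to V'$ followed by a subgroup, its image. The centralizers and fixed points of $V$ and $V'$ agree.*

For a subgroup $Q$, let $G/Q$ be the fibre of $BQ\to BG$. It is tame, since only the null component of $BQ^{B\mathbb Z/p}$ lies over the null component of $BG^{B\mathbb Z/p}$. The *Weyl group* is
$$W(Q)=(G/Q)^Q={\rm End}_{BG}(BQ).$$
An endomorphism over $BG$ is injective on $Q$, hence invertible. The kernel of $\pi_0W(Q)\to{\rm Out}(Q)$ is a quotient of $\pi_1(BG^{BQ})$, and both this group and ${\rm Out}(Q)$ are virtually pro-$p$. So $W(Q)$ is a group. It acts on $Z^Q$.

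The space $BW(Q)$ classifies fibrations with fibre $BQ$ together with a map of the total space to $BG$ extending the given map. For abelian $Q$ we have ${\rm Aut}(BQ)=BQ\rtimes{\rm Aut}(Q)$. The total space of the tautological fibration is then a component of $(BG^{BQ})_{h{\rm Aut}(Q)}$. In particular there is a principal fibration
$$BQ\to BC_G(Q)\to B\ker\big(W(Q)\to{\rm Aut}(Q)\big).\tag{2.2}$$

**Lemma 2.3.** *The subgroups of $W(Q)$ are the quotients $P/Q$ of subgroups $P$ of $G$ containing $Q$ as a normal subgroup. We have $(Z^Q)^{P/Q}=Z^P$. The Weyl group of $P/Q$ in $W(Q)$ is the stabilizer of $Q$ in $W(P)$.*

*Proof.* Maps $B\bar P\to BW(Q)$ correspond to extensions $Q\to P\to\bar P$ with a map $BP\to BG$ extending the given one. If some $\mathbb Z/p\subset\bar P$ is null, its preimage is $Q\times\mathbb Z/p$ with the second factor null in $G$.

Conversely, let $g\in P$ of order $p$ be null in $G$. Then $g\notin Q$, and we may assume $P=Q\langle g\rangle$. Suppose $g$ is not central, and choose a finite subgroup containing $g$ noncentrally. In it, some element normalizes the centralizer of $g$ without centralizing $g$. This gives a conjugate $g'\ne g$ commuting with $g$. By (2.1), the element $g^{-1}g'\in Q$ is null, which is impossible. Thus $P=Q\times\langle g\rangle$. By tameness $BP\to BG$ factors through $BQ$, so $g$ is null in $W(Q)$.

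The second claim is transitivity of homotopy fixed points. For the third, automorphisms of $B\bar P$ over $BW(Q)$ are automorphisms of the fibration $BP\to B\bar P$ compatible with the map to $BG$. These form the components of $W(P)$ preserving $Q$, because $B\bar P^{B\bar P}\to B\bar P^{BP}$ is an inclusion of components. ∎

For $G$ pro-$p$, put $H_G(Z)=H^*(Z_{hG},BG)$. If $n$ is the lowest degree with $\tilde H^nZ\neq0$, then
$$H^n_G(Z)=(\tilde H^nZ)^{\pi_0G}\ne0.\tag{2.4}$$
So $H_G$ detects contractibility.

The *support* ${\rm supp}\,Z$ consists of the subgroups $P$ such that $Z^Q\not\simeq *$ for every finite $Q\subset P$. Contractibility of $Z^Q$ passes to every group in which $Q$ is subnormal. Hence $Z^P\not\simeq *$ implies $P\in{\rm supp}\,Z$, and the converse holds for finite $P$.

Finally, $\langle\,\cdots\rangle$ denotes a thick subcategory of the Spanier–Whitehead category of $G$-spaces, obtained by inverting suspension.

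## 3. Noetherian actions

Let $G$ be pro-$p$. Call an $H^*BG$-module *Noetherian* if it is finitely generated over a finitely generated subalgebra. We do not assume that $H^*BG$ itself is finitely generated. For an unstable module $M$ and an elementary abelian subgroup $V$, let $M[V]$ be the corresponding component of $\mathsf T_VM$. We write $\dim$ for Krull dimension.

**Lemma 3.1 (Rector, Henn).** *Let $M$ be a Noetherian unstable $H^*BG$-module.*

1. *Each $M[V]$ is Noetherian over $H^*BG$.*
2. *$M[V]\neq0$ for only finitely many conjugacy classes of $V$. Their maximal rank is $\dim M$.*
3. *If $H^*BV$ is finite over a finitely generated subalgebra $R\subset H^*BG$ for each such $V$, then $M$ is finite over $R$.*

*Proof.* The ideal ${\rm Ann}\,M$ is Steenrod invariant, so $K=H^*BG/{\rm Ann}\,M$ is a Noetherian unstable algebra. Part (1) is [H, Corollary 1.12]. By Henn's comparison of supports [H, §2], $M[V]\ne0$ exactly when $H^*BG\to H^*BV$ factors through $K$. There are finitely many such classes of $V$, and they detect $K$ modulo nilpotents [Re, BZ]. This gives (2) and (3). ∎

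We also use the following consequence of Serre's description of Steenrod invariant primes [S]. If $BV\to Y$ is essential on every $\mathbb Z/p\subset V$, then $H^*BV$ is finite over $H^*Y$. Applying Lemma 3.1(3) to $H^*BP$ gives the same statement for every $p$-toral $P$.

If $M=H_G(Z)$ is Noetherian, then $M[V]=H_{C_G(V)}(Z^V)$. From $\mathsf T_U\mathsf T_V=\mathsf T_{U\times V}$ and (2.1) we get
$$M[V][U]=\bigoplus_\chi M[{\rm im}\,\chi],\tag{$*$}$$
where $\chi$ runs over the classes $B(U\times V)\to BG$ restricting to the given subgroups.

**Lemma 3.2.** *Let $G'$ be open in a pro-$p$ group $G$. Then $H_G(Z)$ is Noetherian if and only if $H_{G'}(Z)$ is.*

*Proof.* We may assume $G'$ is normal of index $p$. One direction follows by filtering $\mathbb F_p[G/G']$ by trivial modules.

For the other, the Evens norm [E] shows that $H^*BG'$ is integral over $H^*BG$. So $H_{G'}(Z)$ is finite over a finitely generated $R\subset H^*BG$. The spectral sequence $H^*(\mathbb Z/p;H_{G'}(Z))\Rightarrow H_G(Z)$ then consists of finite $R[y]$-modules, where $y$ generates $H^2(\mathbb Z/p)$. ∎

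For any group $G$, call $Z$ *Noetherian* if $H_{G'}(Z)$ is Noetherian for one, hence every, open pro-$p$ subgroup $G'$. Noetherian $G$-spaces form a thick subcategory. It contains every $G/P_+$, by the consequence of Serre's theorem above.

**Lemma 3.3 (central quotients).** *Let $BC\to BG\to BG'$ be a principal fibration, where $G,G'$ are pro-$p$ groups and $C\cong\mathbb Z/p$ is a subgroup of $G$. A $G'$-space $Z$ that is Noetherian over $G$ is Noetherian over $G'$.*

*Proof.* The action of $BC$ on $BG$ makes the image of $H^*BG\to H^*BC$ a subcomodule. It contains a positive power of $y$, hence some $y^{p^n}$. Choose $\zeta\in H^*BG$ restricting to $y^{p^n}$, and put $M=H_G(Z)$.

Let $V$ be an elementary abelian subgroup of $G$, and let $V/V_0$ be its image in $G'$. Then $V_0$ embeds in $C$, and $H^*B(V/V_0)$ is finite over $H^*BG'$. So $H^*BV$ is finite over $H^*BG'[\zeta]$. By Lemma 3.1, $M$ is finite over $R[\zeta]$ for some finitely generated $R\subset H^*BG'$.

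The fibration is pulled back from the path fibration over $K(\mathbb Z/p,2)$. Local systems of $\mathbb F_p$-complexes on $K(\mathbb Z/p,2)$ are modules over the Pontryagin algebra $C_*(BC)$. By Cartan [Ca], this differential graded algebra is equivalent to
$$B=\Lambda(u)\otimes\bigotimes_{j\ge0}\mathbb F_p[\gamma_j]/(\gamma_j^p),\qquad |u|=1,\quad|\gamma_j|=2p^j,$$
with zero differential. Write $H(L)$ for the cohomology of $(Z_{hG'},BG')$ with coefficients in a $B$-module $L$. Then $H(\mathbb F_p)=H_{G'}(Z)$ and $H(B^*)=M$, where $B^*$ is the graded dual.

Let $B_n=B/(\gamma_j:j\geq n)$. Then $B_n^*\subset B^*$ is the part in cohomological degrees below $2p^n$. Over $BG'$ it therefore maps by an equivalence to the cone of multiplication by $\zeta$. So $H(B_n^*)$ is an extension of the kernel and cokernel of $\zeta$ on $M$, and is finite over $R$. Since $B_n^*$ is a shift of $B_n$, the module $H(L)$ is finite over $R$ for every perfect $B_n$-module $L$.

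Each of the $n+1$ tensor factors of $B_n$ has the form $\mathbb F_p[\gamma]/(\gamma^m)$. Its periodic resolution gives a self-map of $\mathbb F_p$, of positive even cohomological degree, with perfect cone. Call these maps $b_1,\dots,b_{n+1}$. Let $L_k$ be the external tensor product of the cones of $b_1,\dots,b_k$ with trivial modules for the remaining factors.

Then $H(L_k)$ is a bounded below module over $R[b_{k+1},\dots,b_{n+1}]$, and it contains $H(L_{k-1})/b_k$ as a submodule. The module $L_{n+1}$ is perfect. By descending induction and the graded Nakayama lemma, $H(L_0)=H_{G'}(Z)$ is finite over $R[b_1,\dots,b_{n+1}]$. On this module the $b_k$ act as classes pulled back from $H^*K(\mathbb Z/p,2)$ to $H^*BG'$. ∎

**Proposition 3.4.** *Let $Z$ be a Noetherian $G$-space. For each finite subgroup $P$, the space $Z^P$ is Noetherian over $W(P)$. The support contains finitely many conjugacy classes of each finite order.*

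*Proof.* For $|P|=p$, pass to a Sylow subgroup and use Lemma 3.1, (2.2) and Lemma 3.3. In general choose a central $C\subset P$ of order $p$. Apply induction to the subgroup $P/C$ of $W(C)$ and the space $Z^C$, using Lemma 2.3. ∎

For noncontractible Noetherian $Z$, let $t(Z)$ be the largest rank of a torus in the support. It is finite by Lemma 3.1. Put $t(*)=-1$.

**Lemma 3.5.** *There is a bound on $|P/T|$ for the groups $P\in{\rm supp}\,Z$ whose maximal torus $T$ has rank $t=t(Z)$.*

*Proof.* For some $m$, the support contains no $(\mathbb Z/p^m)^{t+1}$. Otherwise Proposition 3.4 and König's lemma would give a torus of rank $t+1$.

The kernel of $GL_t(\mathbb Z_p)\to GL_t(\mathbb Z/p^2)$ is torsion free. So $C_P(T)$ has bounded index in $P$, and we may assume $T$ is central. Then $P$ is nilpotent, and a maximal abelian normal subgroup $A$ is self-centralizing. Write $A=T\times A'$. The group $A'$ has bounded rank and exponent less than $p^m$. Elements of $P/A$ are determined by the maps $A'\to A[p^m]$ that they induce. So both $|A/T|$ and $|P/A|$ are bounded. ∎

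## 4. Attaching cells

**Lemma 4.1.** *Let $Z$ be Noetherian and $P\in{\rm supp}\,Z$. Suppose $Z^P$ is Noetherian over $W(P)$, and $Z^{P'}\simeq *$ whenever $P'$ contains $P$ with index $p$. Then there is a $G$-space $Z^+$, built from $Z$ and $G/P_+$ by finitely many suspensions, wedges and cones, such that*
$$(Z^+)^P\simeq *\qquad\text{and}\qquad Z\in\langle Z^+,G/P_+\rangle .$$
*In particular, $Z^+$ is Noetherian and ${\rm supp}\,Z^+\subset{\rm supp}\,Z$.*

*Proof.* By Lemmas 2.3 and 3.1, $H_S(Z^P)$ is finite dimensional for every open pro-$p$ subgroup $S$ of $W=W(P)$. Choose a normal one, $W^0$, and put $D=W/W^0$.

Let $K(Z)$ be the dual of the cochain complex computing $H_{W^0}(Z^P)$. It is a complex of $\mathbb F_pD$-modules with finite total homology. Its homotopy orbits under a Sylow subgroup of $D$ also have finite total homology, so it is perfect. The functor $K$ preserves cofibre sequences, and $K(G/P_+)=\mathbb F_pD$.

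Suspend $Z$ twice. If $n$ is the lowest degree with $H_nK(Z)\neq0$, then (2.4) and the Hurewicz theorem show that $\pi_n(Z^P)\to H_nK(Z)$ is onto. Elements of $\pi_n(Z^P)$ are $G$-maps $G/P_+\wedge S^n\to Z$. So we can kill $H_nK(Z)$ with finitely many cells.

Repeat this beyond the length of a finite projective model of $K(Z)$. We obtain $Z_1$ such that $K(Z_1)$ is a finitely generated projective module $\Pi$ in a single degree $n$. Coning off a free cover of $\Pi$ gives $Z_2$, where $K(Z_2)$ is a module $\Pi'$ in degree $n+1$ and $\Pi\oplus\Pi'$ is free.

Now $K(\Sigma Z_1\vee Z_2)$ is free and concentrated in degree $n+1$. Cone off a basis to obtain $Z^+$. Then $K(Z^+)=0$, so $(Z^+)^P\simeq *$. The thick subcategory $\langle Z^+,G/P_+\rangle$ contains $Z_1$, and hence $Z$. ∎

## 5. Stabilization along a torus

**Proposition 5.1.** *Let $Z$ be Noetherian. Let $f:BP\to BG$ be maximal in ${\rm supp}\,Z$, and suppose its maximal torus $T$ is central.*

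1. *$Z^P$ is noncontractible and Noetherian over $W(P)$.*
2. *There is a finite $P'\subset P$ such that every subgroup $f':BP\to BG$ in ${\rm supp}\,Z$ that is homotopic to $f$ on $BP'$ is conjugate to $f$.*

*Proof.* For finite $P$ this follows from Proposition 3.4. Otherwise, the elements of order at most $|P/T|$ generate a finite characteristic subgroup $Q$ with $QT=P$. By Lemma 2.3 and Proposition 3.4, we may replace $(G,Z,P)$ by $(W(Q),Z^Q,P/Q)$. A torus lifts to every open subgroup. So we may assume that $G$ is pro-$p$ and that $P=T$ is a torus of rank $t\ge1$.

**Step 1: the tower.** Put
$$T_i=T[p^i],\quad V_i=T_i/T_{i-1},\quad Z_i=Z^{T_i},\quad G_i=\ker\big(W(T_i)\to{\rm Aut}(T_1)\big).$$
Each $G_i$ is pro-$p$ and has $T/T_i$ as a subgroup. For $i\geq2$, let $C_i$ be the centralizer of $V_i$ in $G_{i-1}$. By (2.2) and Lemma 2.3 there is a principal fibration $BV_i\to BC_i\to BG_i$. Put
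$$M_i=H_{C_i}(Z_i),\qquad N_i=H_{G_i}(Z_i),$$
and let $\rho_i:N_i\to N_i[V_{i+1}]=M_{i+1}$ be restriction. These modules are nonzero and Noetherian. We will show that $\rho_i$ is an isomorphism for large $i$.

The tautological $BT_i$-fibration over $BG_i$ is classified by a local system $\mathcal A$ with stalk $T_i$ and a class $a\in H^2(BG_i;\mathcal A)$. The system $\mathcal A/p=V_i$ is constant, and $\alpha=a\bmod p$ classifies $BC_i\to BG_i$. On $B(T/T_i)$, the class $\alpha$ classifies the extension $T/T_{i-1}$. Its components are therefore polynomial generators of $H^*B(T/T_i)$. On $BV_{i+1}$ it is the Bockstein of an isomorphism $V_{i+1}\to V_i$. Consequently, only the identity automorphism of $V_{i+1}$ preserves the homotopy class $BV_{i+1}\to BG_i$.

**Step 2: $\dim M_i\le t$ for some $i\geq3$.** Suppose not. By Lemma 3.1 and $(*)$, for each $i\geq 3$ the support of $Z_{i-1}$ contains a subgroup $V_i\times\mathbb Z/p$. Its preimage is a group $\langle T_i,g\rangle\in{\rm supp}\,Z$ with $g\notin T_i$ and $g^p\in T_{i-1}$.

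Write $T_i$ additively, let $\gamma$ be conjugation by $g$, and choose $v\in T_i$ with $pv=-g^p$. Then
$$(vg)^p=\sum_{k=0}^{p-1}(\gamma^k-1)v.$$
This element is killed by $p$, because $\gamma$ fixes $pv$. So we may arrange that $g^p\in T_1$. Then $\langle T_j,g\rangle$ contains $T_j$ with index $p$ for every $1\le j\le i$.

For each $j$ there are finitely many such extensions of $f|BT_j$ in the support, with $g$ marked, by Proposition 3.4. König's lemma gives an extension $\langle T,g\rangle$ of $f$ in the support. This contradicts maximality.

**Step 3: a Smith inequality.** Let $h_M(s)$ denote the Hilbert series, and put
$$e(M)=\lim_{s\to1^-}(1-s^2)^th_M(s).$$
This is finite exactly when $\dim M\le t$, and zero exactly when $\dim M<t$. Suppose $i\ge3$ and $\dim M_i\le t$. We claim:

* (a) $h_{M_i}=q_i(s)/(1-s^2)^t$, where $q_i$ is a polynomial with nonnegative integer coefficients.
* (b) $e(N_i)\le e(M_i)$.
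* (c) If equality holds in (b), then $h_{N_i}=h_{M_i}$, and $N_i$ has no nonzero submodule of dimension less than $t$.

Write $V=V_i$, and let $x\in H^1(BV;V)$ be the tautological class. On $BG_i\times BV$, let $\partial$ be the connecting map of $0\to\mathcal A/p^2\to\mathcal A/p^3\to V\to0$. Put
$$b=a-\partial x\in H^2(BG_i\times BV;\mathcal A/p^2).$$
Let $Y\to BG_i\times BV$ be the principal $BV$-fibration classified by $b\bmod p$. On $Y$, the canonical nullhomotopy of $b\bmod p$ lifts $b$ to a class
$$\zeta\in H^2(Y;p\mathcal A/p^2\mathcal A)=H^2(Y;V).$$
On the fibre $BV$, this class is, up to sign, the Bockstein of the tautological class. We regard $x$, $y=\beta x$ and $\zeta$ as $t$-tuples of mod $p$ classes. Let $\tilde M$ be the relative cohomology of the Borel construction of $Z_i$, pulled back to $Y$. We compute it using the two projections of $Y$.

The fibre of $Y\to BG_i$ is $B(\mathbb Z/p^2)^t$, whose cohomology is $\Lambda(x)\otimes\mathbb F_p[\zeta]$. By Leray–Hirsch, $H^*Y$ is free over $H^*BG_i$, and
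$$\tilde M=H^*Y\otimes_{H^*BG_i}N_i,\qquad h_{\tilde M}=h_{N_i}/(1-s)^t.\tag{5.2}$$

The fibre of $Y\to BV$ is $BC_i$. We first check that $M_i$ is free over $\mathbb F_p[\zeta]$, by the argument of Broto and Henn [BH]. The action of $BV$ makes $M_i$ a module retract of $H^*BV\otimes M_i$. Filter the latter by degree in $M_i$. On the quotients, $\zeta$ acts through its restriction to $H^*BV$, so they are free. Thus $M_i$ is graded projective, hence free. Its rank is finite because $\dim M_i\le t$. This proves (a).

Now consider the Serre spectral sequence $H^*(V;M_i)\Rightarrow\tilde M$ of modules over $S=\mathbb F_p[y,\zeta]$. Start it at $E_1={\rm Hom}_V(F_\bullet,M_i)$, where $F_\bullet$ is the tensor product of $t$ standard periodic resolutions and $y$ acts by the periodicity operators. Then $E_1$ is $S$-free of rank $2^te(M_i)$, with Hilbert series $h_{M_i}/(1-s)^t$. By (5.2), $E_\infty$ has rank $2^te(N_i)$. This proves (b).

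A nonzero differential on a free $S$-module lowers the rank. So equality in (b) forces $E_1=E_\infty$. Then $h_{N_i}=h_{M_i}$, and $\tilde M$ is $S$-free. A nonzero submodule of $N_i$ of dimension less than $t$ would, by (5.2), give a nonzero $S$-submodule of $\tilde M$ of dimension less than $2t$. This is impossible, which proves (c).

**Step 4: stabilization.** Suppose $\dim N_i\le t$. Let $U$ be an elementary abelian subgroup of $G_i$ of rank at least $t$. A nonzero summand of $M_{i+1}[U]$ in $(*)$ has ${\rm im}\,\chi$ of rank at most $t$. So both $U$ and $V_{i+1}$ map isomorphically onto ${\rm im}\,\chi$. Hence
$$M_{i+1}[U]\neq0\ \Longrightarrow\ U\text{ is conjugate to }V_{i+1}.\tag{5.3}$$
By Step 1 there is at most one such $\chi$. By (2.1), $N_i[U]$ maps isomorphically to its summand. So $\rho_i[U]$ is always onto. Lemma 3.1 now gives $\dim M_{i+1}\le t$ and $\dim{\rm coker}\,\rho_i<t$.

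Starting from Step 2, we obtain inductively
$$e(M_i)\ge e(N_i)\ge e(M_{i+1})\geq\cdots.$$
The numbers $e(M_i)=q_i(1)$ are positive integers, so eventually all these inequalities are equalities. Then $e(\ker\rho_i)=0$, so $\rho_i$ is injective by (c).

It follows that $q_i\le q_{i+1}$ on $(0,1)$, with equality at $1$. Hence $q_{i+1}'(1)\le q_i'(1)$. The coefficients are nonnegative integers, so only finitely many polynomials occur. The sequence is monotone, so it is eventually constant. Thus there is a $j$ such that $\rho_i$ is an isomorphism for all $i\ge j$.

**Step 5: proof of (1).** For $i\geq j$, let $B_i$ be the total space of the tautological $B(T_i/T_j)$-fibration over $BG_i$. Then
$$B_j=BG_j,\qquad B_{i+1}=B_i\times_{BG_i}BC_{i+1}.$$
By Eilenberg–Moore and Step 4, the relative cohomology of $Z_i$ over $B_i$ is independent of $i$. It equals $N_j$.

As in §2, $B_i$ is a component of $(BG_j^{B(T_i/T_j)})_{h\Gamma_i}$, where $\Gamma_i$ consists of the automorphisms congruent to $1$ modulo $p$. Passing to the limit, $B_\infty=\lim B_i$ is the total space of the tautological $B(T/T_j)$-fibration over $BW^0$, where $W^0=\ker(W(T)\to{\rm Aut}(T_1))$.

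So the relative cohomology of $Z^T=\lim Z_i$ over $B_\infty$ is $N_j$. The components of $\alpha\in H^2(BG_j;V_j)$ generate the cohomology of the fibre $B(T/T_j)$. Leray–Hirsch gives
$$N_j\cong H_{W^0}(Z^T)\otimes\mathbb F_p[\alpha].$$
Therefore $H_{W^0}(Z^T)$ has total dimension $e(N_j)$, which is finite and nonzero.

**Step 6: proof of (2).** Take $P'=T_j$. Suppose $f'$ agrees with $f$ on $T_i$, up to an automorphism of $T_i$, for some $i\geq j$. Then $f'|T_{i+1}$ defines an elementary abelian subgroup $U$ of $G_i$ of rank $t$, with $N_i[U]\ne0$. Since $\rho_i$ is an isomorphism, (5.3) shows that $U$ is conjugate to $V_{i+1}$. So $f'$ agrees with $f$ on $T_{i+1}$ up to an automorphism.

Thus the closed sets $\{\gamma\in GL_t(\mathbb Z_p):f'\simeq f\gamma\text{ on }BT_i\}$ are nonempty and decreasing. An element $\gamma$ of their intersection satisfies $f'\simeq f\gamma$. ∎

## 6. Proof of Theorem A

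**Proposition 6.1.** *Let $Z$ be Noetherian, with $t=t(Z)\geq0$. Its support contains finitely many conjugacy classes of tori of rank $t$. For each such torus $T$, the space $Z^T$ is noncontractible and Noetherian over $W(T)$.*

*Proof.* We may assume $t\ge1$. By Proposition 3.4 there are finitely many choices for $A=T[p^2]$. Fix one, and put
$$G'=\ker\big(W(A)\to{\rm Aut}(A)\big),\qquad Z'=Z^A.$$
Then $Z'$ is Noetherian and $t(Z')\leq t$.

Let $\mathcal T$ consist of the rank $t$ tori $\bar T$ in $G'$ for which $\bar T[p]$ has preimage $(\mathbb Z/p^3)^t$ in $G$. It contains all the tori $T/A$. By Lemma 2.3, it suffices to prove the assertions for $Z'$ and the members of $\mathcal T$.

Let $\mathcal P$ consist of the subgroups of $G'$ whose maximal torus lies in $\mathcal T$. We claim that each of them centralizes its maximal torus $\bar T$. The preimage of $\bar T$ is a central extension of a torus by a finite group, so it is abelian. Its $p$-torsion has rank $t$, so it is a torus with $p^2$-torsion $A$. A finite group of automorphisms of this torus that fixes $A$ pointwise is trivial. This proves the claim.

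By Lemma 3.5, the index of the maximal torus is bounded on $\mathcal P\cap{\rm supp}\,Z'$. So each $\bar T\in\mathcal T\cap{\rm supp}\,Z'$ lies in a maximal element $P$ of the support, and $P\in\mathcal P$. Proposition 5.1 gives $(Z')^P\not\simeq *$. Hence $(Z')^{\bar T}\not\simeq *$.

Next consider the members of $\mathcal P\cap{\rm supp}\,Z'$ for which this index is largest. They are maximal in the support. They have finitely many isomorphism types, since $H^2(\pi;\bar T)$ is finite for finite $\pi$. For each type, their homotopy classes form an inverse limit of finite sets, by Proposition 3.4. Conjugacy classes are open in this compact set, by Proposition 5.1(2). So there are finitely many conjugacy classes.

Apply Proposition 5.1(1) and Lemma 4.1 to one such $P$. The resulting space has contractible $P$-fixed points. If $P$ were still in its support, it would be maximal there, contradicting Proposition 5.1(1). So $P$ has been removed from the support.

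Remove the other classes in turn, and then repeat with the next index. After finitely many steps we obtain
$$Z'\in\langle Z^+,(G'/P_1)_+,\dots,(G'/P_k)_+\rangle,\qquad P_l\in\mathcal P,\qquad\mathcal P\cap{\rm supp}\,Z^+=\varnothing.$$

Now take fixed points under $\bar T\in\mathcal T$. The space $(Z^+)^{\bar T}$ is contractible. The space $(G'/P_l)^{\bar T}$ is empty unless $\bar T$ is conjugate to the maximal torus of $P_l$. In that case it is the orbit $W(\bar T)/(P_l/\bar T)$, as one sees by taking fixed points of the finite principal covering $G'/\bar T\to G'/P_l$. So $(Z')^{\bar T}$ is Noetherian, and it is contractible for all but finitely many classes of $\bar T$. ∎

**Theorem 6.2.** *Every Noetherian $G$-space $Z$ lies in $\langle G/P_+:P\in{\rm supp}\,Z\rangle$.*

*Proof.* Assume $t=t(Z)\geq0$. Let $\nu$ be the number of conjugacy classes of subgroups $P$ with $Z^P\not\simeq *$ whose maximal torus $T$ has rank $t$. Proposition 6.1 gives $\nu\geq1$ and leaves finitely many choices for $T$. Lemma 3.5 and Proposition 3.4, applied to $Z^T$, show that $\nu$ is finite. We induct on $(t,\nu)$.

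Choose such a $P$ with $|P/T|$ largest. By Propositions 6.1 and 3.4, $Z^P=(Z^T)^{P/T}$ is Noetherian over $W(P)$. Lemma 4.1 therefore applies and gives $Z^+$, with $t(Z^+)\le t$.

Let $P'$ have maximal torus of rank $t$, and suppose $(Z^+)^{P'}\not\simeq *$. Then either $Z^{P'}\not\simeq *$, or $P'$ is conjugate into $P$. In the second case it is subnormal in $P$, so again $Z^{P'}\not\simeq *$. Thus no new class is counted for $Z^+$, and $P$ is no longer counted. So $(t,\nu)$ has decreased. ∎

*Proof of Theorem A.* Assume (1), and put $G=\Omega X^\vee$. Then $S^0$ is a Noetherian $G$-space. By Theorem 6.2, it is a retract of a finite iterated extension of shifts of objects $G/P_+$.

Given $F$, the functor $Z\mapsto{\rm cofib}\big(F(BG)\to F(Z_{hG})\big)$ extends to an exact functor on the Spanier–Whitehead category. It sends $S^0$ to $F(X^\vee)$ and $G/P_+$ to $F(BP)$. This proves (2).

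Conversely, apply (2) to cochains, with values in the opposite of the category of $C^*X$-modules. The $H^*BP_j$ are all finite over one finitely generated subalgebra of $H^*X$. Hence so is $H^*X$. ∎

## 7. Proof of Theorem B

For a spectrum $E$ and a $p$-profinite space $Y=\{Y_\lambda\}$, put
$$E^Y=\Big(\lim_n\,\mathop{\rm colim}_\lambda\, F(Y_{\lambda+},\tau_{\le n}E)\Big)^\wedge_p .$$
Modulo $p$, each stage has an Atiyah–Hirzebruch spectral sequence with finitely many terms in each degree. It follows that $Y\mapsto E^Y$ takes finite colimits to limits. It also follows that $E^Y$ is the usual function spectrum into $E^\wedge_p$ when $Y$ is the completion of a space with degreewise finite $H^*$.

Let $\mathcal I$ be the $\infty$-category of spaces $BP$, for finite $p$-groups $P$, and maps injective on $\pi_1$. For $Y$ over $X^\vee$, let $Y(P)\subset Y^{BP}$ be the open and closed part consisting of maps whose composite to $X^\vee$ is a subgroup. For a functor $E$ from $\mathcal I^{\rm op}$ to spectra, define the end
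$$E_{\rm orb}(Y)=\int_{P\in\mathcal I}E(P)^{Y(P)}.$$
This takes finite colimits in $Y$ to limits, so Theorem A applies to it.

Let $Q=\bigcup Q_k$ be a subgroup of $X$, with $Q_k$ finite. Then $BQ(P)$ is the completion of $\mathop{\rm colim}_k\mathcal I(P,Q_k)$. By the Yoneda lemma,
$$E_{\rm orb}(BQ)=\lim_kE(Q_k)^\wedge_p.\tag{7.1}$$

For a system $\mathcal N$ of finitely generated $\mathbb Z_p$-modules on $\mathcal I^{\rm op}$, put $H^s_{\rm orb}(Y;\mathcal N)=\pi_{-s}(H\mathcal N)_{\rm orb}(Y)$. This vanishes for $s<0$. The group $H^0_{\rm orb}(X;\mathcal N)$ is the limit of $\mathcal N$ over the finite subgroups of $X$.

**(1)** By (7.1) and the vanishing of $\lim^1$ for compact groups, $H^s_{\rm orb}(BQ;\mathcal N)=0$ for $s\ne0$. Theorem A gives $H^s_{\rm orb}(X;\mathcal N)=0$ for $s>d=\max d_j$, for every $\mathcal N$.

Take $E(P)=\mathbb S^{BP}$. By Carlsson's theorem, $\pi_{-q}E(P)=\pi^q_P(*)^\wedge_p$. This group is zero for $q>0$, equals $A(P)^\wedge_p$ for $q=0$, and is finite for $q<0$.

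Projection to the trivial group gives a natural map $E_{\rm orb}(Y)\to\mathbb S^Y$. By (7.1) it is an equivalence for $Y=BQ$. By Theorem A it is an equivalence for $Y=X^\vee$. The Postnikov tower of $E$ now gives the spectral sequence. It converges strongly because it has finitely many columns.

**(2)** An element of the kernel restricts to zero in $\pi^0(BQ)=\lim_k\pi^0(BQ_k)$ for every subgroup $Q$. Apply Theorem A to the $\mathbb S^X$-modules $\mathbb S^Y$. It shows that a product of $N$ such elements annihilates $\pi^*(X)$, and so is zero.

**(3)** By Proposition 3.4 and Lemma 3.5, there are finitely many classes of finite subgroups exactly when $X$ contains no nontrivial torus. In that case the $P_j$ in Theorem A are finite. So one power of $p$ kills $H^n(X;\mathbb Z_p)$ for large $n$.

Conversely, suppose there is such a power of $p$ and that $X$ contains a torus $T\ne1$. Choose $u\in H^*X$ of positive even degree that is nonzero on $BT$. The class $u^{p^k}$ lifts modulo $p^{k+1}$, so its integral Bockstein is divisible by $p^k$. For large $k$ this Bockstein vanishes, and $u^{p^k}$ lifts to $H^*(X;\mathbb Z_p)$. The lift has infinite order on $BT$, a contradiction.

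Assume now that there is no torus. Theorem A shows that the groups $E_2^{s,q}$ are finitely generated over $\mathbb Z_p$, and finite for $q<0$. This proves the finite generation of $\pi^n(X)$ and the claim about the kernel and cokernel. It also gives
$$\pi^n(X)\otimes\mathbb Q\cong H^n_{\rm orb}(X;A^\wedge_p)\otimes\mathbb Q.$$

Counting $P$-fixed points defines maps $A(P)^\wedge_p\to\mathbb Z_p$. These give a transformation of cohomology theories
$$H^n_{\rm orb}(Y;A^\wedge_p)\otimes\mathbb Q\to\bigoplus_PH^n(Y(P);\mathbb Q_p)^{{\rm Out}(P)},$$
where $P$ runs over the isomorphism types occurring in $X$, and $H^n(-;\mathbb Q_p)$ means $H^n(-;\mathbb Z_p)\otimes\mathbb Q$. For $Y=BQ$, this is Burnside's isomorphism given by marks. By Theorem A it is an isomorphism for $X$, which is the stated formula.

Finally, $K(m)^*BP$ is finite dimensional for finite $P$ [Rav]. Theorem A gives the same for $X$. ∎

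**Corollary 7.2.** *Let $\Gamma$ be a discrete group such that $H^*(\Gamma;\mathbb Z)$ is a finitely generated ring and $H^*(\Gamma;\mathbb Q)$ is finite dimensional. Then the integral stable cohomotopy of $B\Gamma$ vanishes in all sufficiently high degrees.*

*Proof.* Each $H^*(\Gamma;\mathbb F_p)$ is a finite module over $H^*(\Gamma;\mathbb Z)$, so Theorem B applies at every prime. The torsion ideal is finitely generated, so one integer kills it. At primes not dividing this integer, mod $p$ cohomology vanishes above the top rational degree, and hence so does $p$-adic cohomotopy. So there is a bound valid for all primes. The cofibre of $\mathbb S\to\prod_p\mathbb S^\wedge_p$ is the rational spectrum $H(\hat{\mathbb Z}/\mathbb Z)$, which also contributes in only finitely many degrees. ∎

## 8. Proof of Theorem C

By Theorem A, the first assertion reduces to $X=BP$. We use Quillen's flag argument, as in [BG, CG].

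Inducing from the maximal torus gives a faithful representation $P\to U(n)$. Let $V_0\subset U(n)$ be the group of diagonal matrices of order dividing $p$, and put $Y=BP\times_{BU(n)}BV_0$. The ring $H^*BV_0$ is finite and free over $H^*BU(n)$. So $C^*Y$ is a nonzero finite free $C^*BP$-module.

The fibre of $Y\to BP$, with a base point added, is therefore a Noetherian $\Omega BP$-space. A finite subgroup in its support maps to $V_0$ over $BU(n)$. This map is injective, because a nontrivial representation of $\mathbb Z/p$ has a nonzero Chern class in positive degree. So the support consists of elementary abelian groups. By Theorem 6.2, $C^*Y$ lies in the thick subcategory generated by the $C^*BV$. Hence so does its retract $C^*BP$.

For stratification we use the descent argument of [BCHV], which we recall because we do not assume that $X$ is $p$-good. Put $R=C^*X$. Let $\mathfrak p$ be a homogeneous prime of $H^*X$, and let $\Gamma_{\mathfrak p}$ be its local cohomology functor. We must show that the localizing subcategory generated by any nonzero module $M=\Gamma_{\mathfrak p}M$ contains $\Gamma_{\mathfrak p}R$.

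Put $M_V=C^*BV\otimes_RM$. Its support lies in the fibre of ${\rm Spec}\,H^*BV$ over $\mathfrak p$. By the first assertion, some $M_V$ is nonzero.

By [BIK], $C^*BV$-modules are stratified, and support pulls back along inclusions of elementary abelian groups. By Rector's theorem [Re, BZ], the homogeneous spectrum of $H^*X$ is the colimit of the spectra of the $H^*BV$. So any two primes over $\mathfrak p$ are joined by a chain of such inclusions. It follows that the support of $M_V$ is the whole fibre over $\mathfrak p$, for every $V$.

Thus $C^*BV\otimes_R\Gamma_{\mathfrak p}R$ lies in the localizing subcategory generated by $M_V$, and hence in that generated by $M$. By the first assertion again, so does $\Gamma_{\mathfrak p}R$. ∎
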